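\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title[Uniform semi-stable reduction for hyperk\"ahler fibrations]{Uniform semi-stable reduction and the canonical bundle formula for hyperk\"ahler fibrations}
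\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a projective degeneration of hyperk\"ahler manifolds with $b_2\geq 7$ acquires a minimal model with reduced semi-log canonical special fiber after a base change whose degree depends only on the deformation type. In particular the degree does not depend on the polarization. This follows from a monodromy criterion analogous to Raynaud's criterion for Abelian varieties. We deduce the analogue for hyperk\"ahler fibrations of Shokurov's conjecture on the singularities of the base. Using the Beauville--Bogomolov decomposition, we also bound the divisorial part of the canonical bundle formula for more general $K$-trivial fibers, with a bound on the polarization required only for the Calabi--Yau factors.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X\to Y$ be a morphism with connected fibers between normal complex projective varieties, and let $(X,\Delta)$ be a klt pair with $K_X+\Delta\sim_{\QQ,f}0$. The canonical bundle formula reads
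$$K_X+\Delta\sim_{\QQ}f^*(K_Y+B_Y+M_Y),$$
and its terms come from $b$-divisors, the divisorial part $\mathbf B_Y$ and the moduli part $\mathbf M_Y$ \cite{Amb04}. For minimal elliptic surfaces, Kodaira's theory controls both. The moduli part comes from the $j$-line, and the coefficients of $B_Y$ are read off from a finite table, except at multiple fibers.

Much of the first statement is now known in general. Fujino proved that $\mathbf M_Y$ is $b$-semi-ample for K3 and Abelian fibers \cite{Fuj03}, Kim proved it for primitive symplectic fibers \cite{Kim24}, and Bakker, Filipazzi, Mauri and Tsimerman proved it for all fibers \cite{BFMT25}. Uniform bounds for its denominators have been given by OpenAI and by Hu, Liu and Shen; see \cite{HLS26}.

This paper concerns the second statement. If $(X,\Delta)$ is $\epsilon$-lc, one asks for a uniform $\delta>0$ such that all coefficients of $\mathbf B_Y$ are at most $1-\delta$. Birkar obtained such a bound in two situations \cite{Bir23}:
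\begin{enumerate}
\item $X$ is of Fano type over $Y$, where it had been conjectured by Shokurov;
\item $X$ carries a relatively big integral divisor of bounded volume on the general fiber.
\end{enumerate}
Multiple elliptic fibers show that some hypothesis is needed. Hyperk\"ahler fibrations are covered by neither case, since a single deformation type has infinitely many polarized moduli spaces.

Behind Kodaira's table lies the fact that an elliptic curve acquires semi-stable reduction after a base change of degree at most $6$. For Abelian varieties, Raynaud's criterion gives a bound independent of any polarization \cite[IX.4.7]{SGA7}. Our main result is a criterion of this kind for hyperk\"ahler manifolds.

A \emph{degeneration} of hyperk\"ahler manifolds is a projective morphism $\cX\to\DD$ from a normal irreducible space onto a disc, which is smooth with hyperk\"ahler fibers over $\DD^*$. We say that it has \emph{slc reduction} if its special fiber can be changed so as to obtain a projective family $\cY\to\DD$ with $K_{\cY}\sim0$ and $(\cY,Y_0)$ log canonical. Then $Y_0$ is reduced and semi-log canonical. This can always be achieved after some base change \cite{Fuj11,KLSV18}, but the construction gives no bound for its degree.

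We call a deformation type \emph{split} if $H^2(X,\QQ)$ has a nonzero subspace of dimension $b_2-3$ which is totally isotropic for the Beauville--Bogomolov form. This forces $b_2\in\{4,5,6\}$. So every type with $b_2\geq7$ is non-split, and this includes all known examples. We write $G$ for the finite group of automorphisms acting trivially on $H^2$. It depends only on the deformation type.

\begin{theo}\label{theo:main}
Fix a non-split deformation type of hyperk\"ahler manifolds. There is an integer $n\geq 3$ with the following property. If the monodromy of a degeneration of this type acts trivially on $H^2(X_t,\ZZ)\otimes\ZZ/n$, then the degeneration has slc reduction after a base change of degree at most $|G|$.

In particular, there is an integer $c$ such that every degeneration of this type has slc reduction after the base change of degree $c$.
\end{theo}

For a prime divisor $P$ on a birational model of $Y$, let $b_P$ be its coefficient in $\mathbf B_Y$. Let $m_P$ be the least multiplicity, in the pull-back of $P$, of a prime divisor over $X$ dominating $P$. For an elliptic surface, $m_P$ is the usual multiplicity of the fiber. If $P$ lies on $Y$ and $\Delta\geq0$, then $1-b_P\leq1/m_P$ by definition. We prove a converse inequality.

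\begin{theo}\label{theo:boundary}
Fix positive integers $d,\nu$ and a finite set $\mathcal S$ of non-split deformation types. There is an integer $c$ with the following property. Let $f\colon(X,\Delta)\to Y$ be as above, with $\Delta\geq0$ and $(X,\Delta)$ $\epsilon$-lc. Suppose that the general fiber $F$ is smooth of dimension $d$ with $K_F\equiv0$. Suppose also that, in its minimal Beauville--Bogomolov cover, the hyperk\"ahler factors have types in $\mathcal S$, and the Calabi--Yau factors have polarizations of degree at most $\nu$. Then
$$1-b_P\geq\frac{\epsilon}{c\,m_P}$$
for every prime divisor $P$ over $Y$. If $F$ is simply connected, for instance hyperk\"ahler, then $1-b_P\geq\epsilon/c$. That is, the generalized pair $(Y,B_Y+\mathbf M_Y)$ is $(\epsilon/c)$-lc.
\end{theo}

According to \cite{EFGMS25} and the recent proofs of the SYZ conjecture \cite{OAI26,EM26}, there are finitely many deformation types with $b_2\geq5$ in each dimension. One may then take for $\mathcal S$ all types of dimension at most $d$ with $b_2\geq7$. Our proofs do not use these results.

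We record two consequences. The first bounds the singularities of minimal models. The second extends families over a base of any dimension, without modifying the base.

\begin{coro}\label{coro:index}
For each non-split type there is an integer $I>0$ with the following property. Let $X$ be a projective variety with canonical singularities, and let $f\colon X\to Y$ be a fibration over a curve with general fiber of this type and $K_X\sim_{\QQ,f}0$. Then $IK_X$ is Cartier, and all components of all fibers have multiplicity at most $I$. If $\kappa(X)=1$, then $|IK_X|$ is free.
\end{coro}

\begin{coro}\label{coro:extend}
Fix a non-split type with $G=1$, such as $\mathrm{K3}^{[g]}$, and let $n$ be as in Theorem \ref{theo:main}. Let $\Sigma$ be an SNC divisor on a smooth quasi-projective variety $Y$. Consider a smooth projective family of this type over $Y\setminus\Sigma$ whose local monodromies on $H^2$ are trivial modulo $n$. Then it extends to a flat projective family over $Y$ whose fibers are semi-log canonical with trivial dualizing sheaf.
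\end{coro}

As in \cite{Fuj03,Kim24}, we work with the period map of $H^2$. The logarithm of a nontrivial unipotent monodromy is given by an isotropic vector $e$ and a vector $v\in e^\perp/e$. We show that slc reduction for a general degeneration with this monodromy, taken modulo $G$, does not depend on the polarization. We also show that it passes from $v_1$ and $v_2$ to $v_1+v_2$ if these vectors have a common polarization. Since the polarization may be changed at every step, the geometry of numbers breaks every long vector $v$ into shorter ones. Only finitely many orbits remain.

We do not treat the split types, nor Calabi--Yau factors of unbounded degree; see Remark \ref{rema:limits}.

\section{Preliminaries}

\subsection{Essential divisors and the canonical bundle formula}
We use the weight function of Kontsevich--Soibelman and Musta\c{t}\u{a}--Nicaise \cite{MN15}.

\medskip
\noindent{\bf Notation and terminology.}
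\begin{enumerate}
\item Discs and polydiscs are shrunk around the origin without mention. We write $\KK$ for the field of germs of meromorphic functions at $0\in\DD$. Its absolute Galois group is $\widehat\ZZ$ and its Brauer group is trivial. We identify projective families over $\DD$, up to a change of the special fiber, with their generic fibers over $\KK$.

\item A \emph{family} over a complex manifold $S$ is a projective surjection $f\colon\cX\to S$ from a normal irreducible space, whose general fiber is connected, has canonical singularities, and satisfies $rK\sim0$ for some $r>0$. A \emph{volume form} is a meromorphic section $\omega$ of $rK_{\cX/S}$ which generates $rK$ on the general fiber.

\item Let $P\subset S$ be a prime divisor, and let $E$ be a prime divisor dominating $P$ on a resolution $W$ of $\cX$. Let $m_E$ be its multiplicity in the pull-back of $P$. Regarding $\omega$ as a section of $rK_{W/S}$, put
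$$\wt(E)=\frac{1+\frac1r\ord_E\omega}{m_E}-1,\qquad \wt_P(\omega)=\min_E\wt(E).$$
We call $E$ \emph{essential} if it attains the minimum. This does not depend on $\omega$.

\item We write $\mu_P$ for the least multiplicity of an essential divisor over $P$. Over a disc we write $\mu(\cX)$, or $\mu(X)$ for the generic fiber $X$. These are bimeromorphic invariants.
\end{enumerate}

On a log resolution of $\divi\omega+f^*P$, the essential divisors are the monomial divisors along the strata of the components of least weight. So $\wt_P$ and $\mu_P$ are computed by components on this one resolution.

\begin{lemm}\label{lemm:basic}
\begin{enumerate}
\item Locally on $P$, there is a nowhere dense analytic subset $Z\subset P$ such that $\wt_P$ and $\mu_P$ are unchanged by restriction to any disc transversal to $P$ at a point outside $Z$.
\item Over a disc, $\int_{X_t}|\omega|^{2/r}=|t|^{2\wt_0(\omega)+o(1)}$.
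\item If $X_d$ is the base change of degree $d$, then $\mu(X_d)\leq\mu(X)\leq d\,\mu(X_d)$. If $\mu(X)$ divides $d$, then $\mu(X_d)=1$.
\item If $X'\to X$ is finite of degree $a$ over $\KK$ and \'etale in codimension one, then $\mu(X)\leq\mu(X')\leq a\,\mu(X)$.
\item If $\mu(X_1)=\mu(X_2)=1$, then $\mu(X_1\times_\KK X_2)=1$.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), remove from $P$ the points where a stratum of a log resolution lying over $P$ is not smooth over $P$, and the points in the closure of the rest of the discriminant. The resolution then restricts to a log resolution over the disc, with the same numerical data. Part (2) is the usual computation on an SNC model \cite{BJ17}.

For (3) and (4), note that $m_E\wt(E)$ is the log discrepancy of $E$ defined by the form $\omega\otimes(dt/t)^r$. Under a finite extension of function fields, this number and $\ord_Et$ are both multiplied by the ramification index. So a divisor upstairs is essential if and only if the divisor below it is. In (3) its multiplicity is $m_E/\gcd(m_E,d)$. In (4) it lies between $m_E$ and $am_E$.

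In (5), the product of two essential divisors of multiplicity one has multiplicity one, and its weight is the sum of their weights. This weight is minimal by (2).
\end{proof}

\begin{lemm}\label{lemm:threshold}
Let $f\colon(X,\Delta)\to Y$ be as in Theorem \ref{theo:boundary}. Then $1-b_P\geq\epsilon/\mu_P$ for every prime divisor $P$ over $Y$.
\end{lemm}

\begin{proof}
Write $a(E;X,\Delta)$ for the log discrepancy. By definition, $1-b_P$ is the minimum of $a(E;X,\Delta)/m_E$ over the divisors $E$ dominating $P$. The divisor $\Delta$ is vertical, since it is effective and numerically trivial on $F$. Let $(W,\Delta_W)$ be a crepant resolution. Then $\Delta_W+\frac1r\divi\omega$ is vertical and relatively numerically trivial. Over the generic point of $P$ it is therefore a multiple of the fiber. So $a(E;X,\Delta)/m_E-\wt(E)$ does not depend on $E$, and every essential divisor computes $1-b_P$. Take one of multiplicity $\mu_P$.
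\end{proof}

\subsection{Extending slc reduction from codimension one}
The next proposition combines two familiar arguments: the contraction of very exceptional divisors \cite{Bir12,Fuj11}, and Ambro's inversion of adjunction for fibrations \cite{Amb04}. We use the finite generation of relative klt adjoint rings with big boundary, proved in \cite{BCHM10}, and in \cite{Fuj22} locally over a complex analytic base.

\begin{prop}\label{prop:purity}
Let $S$ be a polydisc or a smooth quasi-projective variety. Let $f\colon\cX\to S$ be a family with $r=1$, and let $\omega$ be a volume form, possibly with values in a line bundle on $S$. Let $U\subset S$ be a dense Zariski open set over which $\cX$ has canonical singularities and $\omega$ has no zeros or poles. Assume that
\begin{enumerate}
\item[(a)] $\wt_Q(\omega)=0$ for every prime divisor $Q$ on every smooth projective modification of $S$;
\item[(b)] $\mu_P=1$ for every prime divisor $P$ on $S$ itself.
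\end{enumerate}
Then there is a bimeromorphic family $p\colon\cY\to S$, equal to $\cX$ over $U$, on which $\omega$ has no zeros or poles, and such that $(\cY,p^*\Sigma)$ is log canonical for every SNC divisor $\Sigma$ on an open subset of $S$. The morphism $p$ is flat with semi-log canonical fibers.
\end{prop}

\begin{proof}
Let $ds$ be a local generator of $K_S$ and put $\Omega=\omega\wedge ds$. A vertical divisor $E$ over $\cX$ dominates a prime divisor $Q$ on some modification of $S$. With multiplicities and weights taken over $Q$, we have
\begin{equation}\label{eq:disc}
1+\ord_E\Omega-\ord_E(f^*\Sigma)=m_E\bigl(\wt(E)+a(Q;S,\Sigma)\bigr).
\end{equation}
By (a), this is at least $0$, and at least $1$ if $\Sigma=0$.

Replace $\cX$ by the relative canonical model of a resolution. This does not change it over $U$. Now $\cX$ has canonical singularities, and $R=\divi\Omega$ is an effective, vertical, $\QQ$-Cartier divisor which represents $K_{\cX}$ over $S$.

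Let $\pi\colon W\to\cX$ be a log resolution. By (b), each prime divisor of $S$ is dominated by a divisor $E\subset W$ with $\ord_E\Omega=0$. Since $\cX$ is canonical, $E$ does not occur in $\pi^*R$. Thus $\pi^*R$ is very exceptional over $S$. The positive part of its relative Nakayama--Zariski decomposition is effective, very exceptional, and a limit of movable classes. It is therefore zero, by the negativity lemma for such divisors (\cite[Lemma 3.3]{Bir12}, \cite[III.5]{Nak04}). Hence, if $H$ is relatively ample and $\alpha>0$ is small and rational, every component of $R$ lies in the relative stable base locus of $K_{\cX}+\alpha H$.

Let $\cY$ be the relative ample model of the big divisor $K_{\cX}+\alpha H$. The map $\cX\dashrightarrow\cY$ is an isomorphism over $U$, where this divisor is ample. It extracts no divisor and it contracts every component of $R$. So $\Omega$ has no zeros or poles on $\cY$, and \eqref{eq:disc} is the log discrepancy of $E$ for $(\cY,p^*\Sigma)$. Horizontal divisors have log discrepancy at least $1$. This proves log canonicity.

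Finally, $\cY$ is canonical, hence Cohen--Macaulay. Take for $\Sigma$ the coordinate hyperplanes at a point of $S$. Successive adjunction shows that the fiber has the expected dimension and is semi-log canonical; see \cite[4.54--4.55]{Kol23}. Flatness follows.
\end{proof}

\begin{rema}\label{rema:curves}
Over a disc, (b) allows us to arrange (a) by multiplying $\omega$ by a power of $t$. So a degeneration has slc reduction if and only if $\mu=1$.

Suppose instead that $S$ is a bidisc in Proposition \ref{prop:purity}, and that all fibers over $U$ have canonical singularities. Let $C$ be a smooth curve germ through the origin which meets $U$. By adjunction, $K_{\cY|_C}\sim0$ and $(\cY|_C,Y_0)$ is log canonical. Hence $\mu(\cX|_C)=1$.
\end{rema}

\subsection{Summary of the Torelli theorem}\label{sec:torelli}
Fix a deformation type of dimension $2g$. Let $(\Lambda,q)$ be its Beauville--Bogomolov lattice, of signature $(3,b-3)$, with $q(x)=(x,x)$. Fix a connected component $\fM$ of the moduli space of marked manifolds $(X,\eta)$. Its stabilizer has finite index in $O(\Lambda)$. We choose a neat subgroup $\Gamma$ of finite index in this stabilizer.

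The component $\fM$ orients the positive $3$-planes in $\Lambda_\RR$. For $q(h)>0$, let
$$\cD_h=\{[z]:q(z)=0,\ (z,\bar z)>0,\ (z,h)=0,\ (\operatorname{Re}z,\operatorname{Im}z,h)\text{ is positively oriented}\}.$$
If $[z]\in\cD_h$ is orthogonal to another positive vector $h'$, then $[z]\in\cD_{h'}$ if and only if $(h,h')>0$. For $h\in\Lambda$, let $\Gamma_h$ be the stabilizer of $h$, and let $\fM_h\subset\fM$ be the locus where $\eta^{-1}(h)$ is ample.

We use the following results of Huybrechts, Verbitsky and Markman \cite{Huy99,Ver13,Mar11}.
\begin{enumerate}
\item[(T1)] Let $(X,\eta),(X',\eta')\in\fM$ have the same period. If $\eta^{-1}\eta'$ maps a K\"ahler class to a K\"ahler class, it is induced by an isomorphism. If $X$ is projective, then in any case $\eta^{-1}\eta'=\rho\circ\phi^*$, where $\phi\colon X\dashrightarrow X'$ is birational and $\rho$ is a product of reflections in classes of prime exceptional divisors.

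\item[(T2)] The period map embeds $\fM_h$ as an open set $\cD_h^\circ\subset\cD_h$. The quotient $U_h=\Gamma_h\backslash\cD_h^\circ$ is dense and Zariski open in the quasi-projective variety $\Gamma_h\backslash\cD_h$.

\item[(T3)] Every point of $\cD_h$ is the period of some $(X,\eta)\in\fM$ on which $\eta^{-1}(h)$ is nef. This follows from the surjectivity of the period map: one reflects $h$ into the movable cone, and then performs flops \cite{MZ13}.
\end{enumerate}

The groups $G$ form a local system in smooth families \cite[Theorem 2.1]{HT13}. Since $\Gamma$ is neat, the algebraic stack of polarized manifolds with a $\Gamma_h$-orbit of markings in $\fM_h$ is a gerbe over $U_h$ with inertia $G$. So the quotient of the universal family by inertia descends to a projective family
$$\cQ_h\to U_h.$$
Its fibers $X/G$ have canonical singularities and trivial canonical bundle, because $G$ preserves the symplectic form. Every $\KK$-point of $U_h$ lifts to the stack, since the Galois group of $\KK$ is free profinite.

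By Borel's theorem \cite{Bor72}, a holomorphic map from the complement of an SNC divisor in $S$ to $\Gamma_h\backslash\cD_h$ extends to a map from $S$ to the Baily--Borel compactification. If its image meets $U_h$, we can therefore pull back a compactification of $\cQ_h$ and obtain a family over $S$. We call this the pull-back of $\cQ_h$.

\subsection{Degenerating periods}\label{sec:periods}
Let $e\in\Lambda$ be primitive and isotropic. For $v\in(e^\perp/e)_\QQ$ put
$$N_{e,v}(x)=(x,e)v-(x,v)e,\qquad L_e=\{v:\exp N_{e,v}\in\Gamma\}.$$
Then $L_e$ is a lattice of signature $(2,b-4)$.

Let $h\in\Lambda\cap e^\perp$ be positive. Choose a rational isotropic vector $e'\perp h$ with $(e,e')=1$, and put $L=\{e,e',h\}^\perp$. The coordinate $w\in L_\CC$ given by
\begin{equation}\label{eq:tube}
z=e'+w-\tfrac12q(w)e,\qquad (z,\bar z)=2q(\operatorname{Im}w),
\end{equation}
identifies $\cD_h$ with $L_\RR+iC$, where $C$ is one half of the positive cone of $L_\RR$. If $v\perp h$, we represent $v$ in $L$, and $\exp(\tau N_{e,v})$ acts by $w\mapsto w+\tau v$.

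We call $(e,v,h)$ \emph{admissible} if $v\in L_e$ is nonzero, orthogonal to $h$, and lies in $\overline C$. Fix $e$ and $v\neq0$ with $q(v)\geq0$. The positive vectors of $\{e,v\}^\perp_\RR$ form two connected components. The condition $v\in\overline C$ is locally constant in $h$, and it holds for exactly one of $\pm h$. So the admissible $h$ are the lattice points in one component. In particular any two of them pair positively.

Write $\ell(t)=\frac{\log t}{2\pi i}$. Consider a map $\DD^*\to U_h$ with unipotent monodromy $T$. If $T=1$, it lifts and extends to a map $\DD\to\cD_h$. Otherwise the nilpotent orbit theorem \cite{Sch73}, with the usual description of degenerations of K3 type (see \cite{FS86}), gives an admissible triple with $T=\exp N_{e,v}$ and
\begin{equation}\label{eq:arc}
w(t)=\ell(t)v+\psi(t).
\end{equation}
Here $\psi$ is holomorphic on $\DD$, and $\psi(0)$ lies in the convex open set $\cB=L_\RR+i(C+\RR v)$. We call such a map an \emph{arc of type} $(e,v,h)$. By $\mu$ of an arc we mean $\mu$ of the pull-back of $\cQ_h$.

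\begin{defi}
Let $(e,v,h)$ be admissible. Pull back $\cQ_h$ by $(t,w)\mapsto\ell(t)v+w$ to a neighborhood of the divisor $P=\{0\}\times\cB$ in $\CC\times\cB$. The triple is \emph{good} if $\mu_P=1$.
\end{defi}

Since $P$ is connected, Lemma \ref{lemm:basic}(1) shows that goodness can be tested on one transversal disc, at a general point near any given point of $P$. Changing markings shows that goodness is invariant under $\Gamma$.

\section{Proof of Theorem \ref{theo:main}}

We keep the notation of \S\S\ref{sec:torelli}--\ref{sec:periods}. The first lemma is a variant of the good reduction theorem of \cite{KLSV18}. Passing to the quotient by $G$ removes the need for a base change.

\begin{lemm}\label{lemm:interior}
Let $\psi\colon\DD\to\cD_h$ be holomorphic with $\psi(\DD^*)\subset\cD_h^\circ$. Then the pull-back of $\cQ_h$ has $\mu=1$.
\end{lemm}

\begin{proof}
Choose $(X_0,\eta)$ with period $\psi(0)$ as in (T3). The local Torelli theorem gives a smooth proper family $\cX\to\DD$ with period map $\psi$, and a line bundle of class $h$ on it. This bundle is nef and big on $X_0$. By the base point free theorem and Kawamata--Viehweg vanishing, a power of it is relatively generated. It defines a bimeromorphic morphism $\cX\to\cY$ onto a projective family, which is birational on $X_0$.

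For $t\neq0$, the class $h$ is nef on $X_t$, and it is ample on some member of $\fM$ with the same period. A K\"ahler class of $X_t$ close to $h$ is then K\"ahler on both. By (T1), $h$ is ample on $X_t$. So $\cX=\cY$ over $\DD^*$, and the pull-back of $\cQ_h$ is the quotient of the generic fiber of $\cY$ by $G$.

A generator of $K_{\cX/\DD}$ has fiber integrals bounded above and below. By Lemma \ref{lemm:basic}(2), $Y_0$ is an essential divisor of multiplicity one. We conclude by Lemma \ref{lemm:basic}(4).
\end{proof}

\begin{lemm}\label{lemm:sum}
\begin{enumerate}
\item If $(e,v,h)$ is good, then every arc of this type has $\mu=1$.
\item If $(e,v_1,h)$ and $(e,v_2,h)$ are good, then so is $(e,v_1+v_2,h)$.
\end{enumerate}
\end{lemm}

\begin{proof}
In both cases we pull back $\cQ_h$ to a bidisc with coordinates $(x,y)$. For (1), write the arc as in \eqref{eq:arc}, choose a general $u\in L_\CC$, and use
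$$w(x,y)=\ell(x)v+\psi(x)+yu,\qquad D=\{x=0\}.$$
For (2), choose a general $w_1\in\cD_h^\circ$ and use
$$w(x,y)=\ell(x)v_1+\ell(y)v_2+w_1,\qquad D=\{xy=0\}.$$
We check the hypotheses of Proposition \ref{prop:purity}, with $U$ the preimage of $U_h$.

Let $\sigma$ be the symplectic form normalized by $(\sigma,e)=1$. It is single valued. The volume form $\omega=\sigma^g$ is meromorphic, by the regularity of the Gauss--Manin connection. By Fujiki's relation and \eqref{eq:tube}, its fiber integral is a constant multiple of $q(\operatorname{Im}w)^g$. Near the origin this is bounded below by a positive constant, and it has at most logarithmic growth along $D$. So (a) follows from Lemma \ref{lemm:basic}(1) and (2). This is the comparison of $H^2$ with the middle cohomology used in \cite{Kim24}.

Condition (b) holds along every curve not contained in $D$, by Lemma \ref{lemm:interior} applied to a general transversal disc. In case (1), the line $\psi(0)+yu$ is not contained in the exceptional set of Lemma \ref{lemm:basic}(1). So goodness gives (b) along $D$. Remark \ref{rema:curves}, applied to $\{y=0\}$, proves (1).

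In case (2), general discs transversal to the components of $D$ are arcs of types $(e,v_1,h)$ and $(e,v_2,h)$. They have $\mu=1$ by (1), so (b) holds. The diagonal gives the map $\ell(t)(v_1+v_2)+w_1$. It passes through $w_1$ at $t=1$, so a small punctured disc maps into $U_h$. By Remark \ref{rema:curves} it has $\mu=1$. Since $w_1$ is general, (2) follows.
\end{proof}

Next we compare different polarizations.

\begin{lemm}\label{lemm:compare}
Consider a multivalued holomorphic map $\DD^*\to\cD_h^\circ\cap\cD_{h'}^\circ$ with unipotent monodromy in $\Gamma_h\cap\Gamma_{h'}$. Then the pull-backs of $\cQ_h$ and $\cQ_{h'}$ are birational over $\KK$.
\end{lemm}

\begin{proof}
Lift the point of $U_h(\KK)$ to a polarized manifold $X$ over $\KK$, with multivalued marking $\eta$. The monodromy acts on the geometric Picard group of $X$ with finite order. Being unipotent, it acts trivially. So all line bundles are defined over $\KK$.

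The variety $X$ and its line bundles are defined over a finitely generated field. Evaluation at a very general $t$ embeds this field in $\CC$, and identifies the geometric Picard group with that of $X_t$. Let $(X'_t,\eta')\in\fM_{h'}$ have the same period as $X_t$, and write $\eta^{-1}\eta'=\rho\circ\phi^*$ as in (T1). The line bundle of class $\phi^*\eta'^{-1}(h')$ has ample model $X'_t$.

Let $X'$ be the ample model of the corresponding line bundle on $X$. It is a hyperk\"ahler manifold over $\KK$, birational to $X$. The isometry $\rho$ is a product of reflections in classes of line bundles on $X$. So it commutes with the monodromy and fixes the periods of all fibers. Hence $\eta\circ\rho\circ\phi^*$ is a multivalued marking of $X'$ with the given periods and monodromy. It lies in $\fM_{h'}$, because it does so at $t$. Thus $X'/G$ is the pull-back of $\cQ_{h'}$.

A birational self-map acting trivially on $H^2$ is an automorphism. So the birational map $X\dashrightarrow X'$ identifies the two groups $G$, and it descends to the quotients.
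\end{proof}

\begin{prop}\label{prop:independent}
Suppose that the deformation type is non-split. Let $(e,v,h)$ and $(e,v,h')$ be admissible. If the second is good, then so is the first.
\end{prop}

\begin{proof}
We construct many Noether--Lefschetz divisors in $\cD_h$ on which a $\Gamma$-translate of $h'$ is a second polarization.

Put $W=\{e,v\}^\perp\subset\Lambda_\QQ$, and let $J$ be its radical. The quadratic space $W/J$ has exactly one positive direction, and it has dimension $b-2-\dim J$. If this dimension were $1$, then $J$ would be isotropic of dimension $b-3$. If $W/J$ were a rational hyperbolic plane, then the preimage of an isotropic line would be isotropic of dimension $b-3$. Both are excluded. It follows that arithmetic subgroups of $SO(W/J)$ are infinite.

By passing through a third admissible vector, we may assume that $h$ and $h'$ are linearly independent modulo $J$. Choose a rational complement $V$ to $J$ in $W$ which contains $h$ and $h'-e$. Then $V^\perp$ has signature $(2,\dim J)$ and contains $e$ and $v$. Choose the vector $e'$ of \eqref{eq:tube} in $V^\perp$, and choose a point $w_0\in\cD_h$ whose period is orthogonal to $V$.

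Let $\gamma_1,\gamma_2,\ldots$ be distinct elements of $\Gamma$ acting trivially on $V^\perp$, and put $h_j=\gamma_jh'$. The triples $(e,v,h_j)$ are good, and $(h,h_j)>0$. Let $u_j$ be the projection of $\gamma_j(h'-e)$ to the negative definite space $V\cap h^\perp$. The vectors $\gamma_j(h'-e)$ lie in a lattice and have the same positive square, and each occurs finitely often. Hence $q(u_j)\to-\infty$.

The condition $(z,h_j)=0$ defines the affine hyperplane
$$H_j=\{w\in L_\CC:(w,u_j)=-1\}.$$
It is invariant under translation by $\CC v$, and $H_j\cap\cD_h=\cD_h\cap\cD_{h_j}$. It does not contain $w_0$, but it contains $w_0-u_j/q(u_j)$, which tends to $w_0$. So no subsequence of the $H_j$ is locally finite at $w_0$.

We claim that, for large $j$, a general point of $H_j\cap\cD_h$ lies in both $\cD_h^\circ$ and $\cD_{h_j}^\circ$. Let $\Pi_j$ be the saturation of $\ZZ h+\ZZ h_j$. Its discriminant tends to infinity in absolute value. Otherwise, along a subsequence, the generators of $\Pi_j\cap h^\perp$ would have bounded square, and the hyperplanes orthogonal to such vectors are locally finite in $\cD_h$. On the other hand, by (T2), the divisors in $\cD_h\setminus\cD_h^\circ$ form finitely many $\Gamma_h$-orbits, and likewise for $h'$. If the claim fails for $j$, then one of these divisors is cut out by $\Pi_j$ in $\cD_h$ or by $\gamma_j^{-1}\Pi_j$ in $\cD_{h'}$. The divisor determines the lattice, so this leaves finitely many possible discriminants. The claim follows.

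Regard $w_0$ as a point of $\cB$, and let $Z$ be the exceptional set of Lemma \ref{lemm:basic}(1) near it. For large $j$, the hyperplane $H_j$ is not contained in $Z$ near $w_0$. So we can choose
$$w\in H_j\cap\cD_h^\circ\cap\cD_{h_j}^\circ$$
near $w_0$ and outside $Z$. The map $t\mapsto\ell(t)v+w$ stays in $H_j$ and passes through $w$. On a small punctured disc it is therefore both an arc of type $(e,v,h)$ and an arc of type $(e,v,h_j)$. For the second polarization it has $\mu=1$, by Lemma \ref{lemm:sum}(1). By Lemma \ref{lemm:compare} the same holds for the first. Since $w\notin Z$, the triple $(e,v,h)$ is good.
\end{proof}

The last ingredient is arithmetic. We use Blaney's theorem \cite{Bla48}. It states that, for each $a\geq2$, there is a constant $c_a$ such that, for every indefinite real quadratic form $q'$ on $\RR^a$ of determinant $D\neq0$, every translate of $\ZZ^a$ contains a vector $u$ with
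$$0<q'(u)\leq c_a|D|^{1/a}.$$

\begin{lemm}\label{lemm:lattice}
Let $M$ be a lattice of signature $(2,a-1)$ with $a\geq2$. If $v\in M$ is primitive and $q(v)$ is sufficiently large, then $v=v_1+v_2$, where $v_1,v_2\in M$ span a plane of signature $(1,1)$, and $q(v_1)$, $q(v_2)$, $(v_1,v_2)$ are all positive.
\end{lemm}

\begin{proof}
After scaling, assume that the form is integral, with discriminant $\pm D$. Put $Q=q(v)$. The ideal $(v,M)$ contains $D$. So for large $Q$ there is a vector $sv+u_0\in M$ with $\frac13\leq s\leq\frac23$ and $u_0\perp v$.

The lattice $M\cap v^\perp$ has signature $(1,a-1)$, and its discriminant is at most $DQ$ in absolute value. Blaney's theorem for $-q$ gives $u\in u_0+(M\cap v^\perp)$ with
$$0<-q(u)\leq c_a(DQ)^{1/a}.$$
For large $Q$ the right side is less than $Q/9$. Take $v_1=sv+u$ and $v_2=(1-s)v-u$. Then $q(v_i)\geq Q/9+q(u)>0$ and $(v_1,v_2)=s(1-s)Q-q(u)>0$.
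\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
If $\Lambda$ has an isotropic vector, then $b\geq5$, since the type is non-split. Let $e$ be primitive and isotropic, and let $v\in L_e$ be nonzero with $q(v)\geq0$. By Proposition \ref{prop:independent}, we may call $(e,v)$ good without naming a polarization. By Lemma \ref{lemm:basic}(3), some $(e,kv)$ with $k>0$ is good, and positive multiples of a good vector are good.

We claim that a single $k$ works for all pairs. There are finitely many $\Gamma$-orbits of vectors $e$, so we may fix $e$. Its stabilizer acts on $L_e$ through a subgroup of finite index in $O(L_e)$. Let $Q_0$ be such that Lemma \ref{lemm:lattice} applies to $L_e$ when $q(v)>Q_0$. The primitive vectors with $0\leq q(v)\leq Q_0$ form finitely many orbits. Choose $k$ which works for all of them.

This settles the isotropic vectors. For positive $v$ we argue by induction on $q(v)$, which ranges over a discrete set. We may assume that $v$ is primitive and $q(v)>Q_0$. Write $v=v_1+v_2$ as in Lemma \ref{lemm:lattice}. Then $q(v_i)<q(v)$, so both $(e,kv_i)$ are good. The orthogonal complement of $v_1,v_2$ in $L_e$ has signature $(1,b-5)$. Hence there is a positive $h\in\Lambda$ orthogonal to $e,v_1,v_2$. Since $(v_1,v_2)>0$, we can choose its sign so that both triples $(e,kv_i,h)$ are admissible. By Lemma \ref{lemm:sum}(2), $(e,kv)$ is good. This proves the claim.

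Write $(e,\Lambda)=d_e\ZZ$. If $\exp N_{e,v}\equiv1\pmod n$, then evaluation on a vector $x$ with $(x,e)=d_e$ shows that $d_ev\in n(e^\perp/e)$. So we can choose $n\geq3$ such that this congruence implies $v\in kL_e$, for every $e$.

Now take a degeneration with generic fiber $X$ and monodromy $T\equiv1\pmod n$. Mark it in $\fM$, and let $h$ be its polarization. Since $T$ is quasi-unipotent and $n\geq3$, it is unipotent. So either $T=1$, or $T=\exp N_{e,v}$ with $v\in kL_e$ and $(e,v,h)$ admissible. In both cases $T\in\Gamma_h$, and $X/G$ is a pull-back of $\cQ_h$. We get $\mu(X/G)=1$, from Lemma \ref{lemm:interior} in the first case, and from the claim and Lemma \ref{lemm:sum}(1) in the second.

By Lemma \ref{lemm:basic}(4), $\mu(X)\leq|G|$. The base change of degree $\mu(X)$ has slc reduction, by Lemma \ref{lemm:basic}(3) and Remark \ref{rema:curves}. For the last assertion, take $c=|G|!\cdot|GL_b(\ZZ/n)|$.
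\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:extend}]
Choose a normal projective extension of the family over $Y$. Let $\lambda$ be the canonical extension of the line bundle $H^{2,0}$. The $g$-th power of the symplectic form is a volume form with values in $\lambda^{-g}$. Canonical extensions commute with pull-back when the monodromy is unipotent. So Schmid's norm estimates \cite{Sch73}, Fujiki's relation and Lemma \ref{lemm:basic}(2) give condition (a) of Proposition \ref{prop:purity}. Theorem \ref{theo:main}, applied to transversal discs, gives (b). Apply the proposition with $U=Y\setminus\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{theo:boundary}}

For the remaining factors of the Beauville--Bogomolov decomposition, the required bound follows from standard results.

\begin{lemm}\label{lemm:factors}
Let $X$ be smooth and projective of dimension $d$ over $\KK$.
\begin{enumerate}
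\item If $X$ is an Abelian variety, then $\mu(X)$ is bounded in terms of $d$.
\item If $X_{\overline\KK}$ is simply connected with trivial canonical bundle, and has a polarization of degree at most $\nu$, then $\mu(X)$ is bounded in terms of $d$ and $\nu$.
\end{enumerate}
\end{lemm}

\begin{proof}
By Lemma \ref{lemm:basic}(3), we may make base changes of bounded degree.

(1) Once the $3$-torsion is rational, $X$ has semi-Abelian reduction \cite[IX.4.7]{SGA7}. Let $\omega$ generate the invariant top forms on the N\'eron model. The identity component of the special fiber has multiplicity one and weight zero. The integral of $|\omega|^2$ is comparable to a power of $|\log|t||$ \cite{FC90}. So this component is essential, by Lemma \ref{lemm:basic}(2).

(2) By Matsusaka's theorem, the geometric fibers form a bounded family. Their Picard groups are therefore lattices of bounded rank, and the Galois action on them has bounded order. So we may assume that the polarization is defined over $\KK$. Then $X$ is a $\KK$-point of a fixed Hilbert scheme of finite type.

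By weak semi-stable reduction \cite{AK00} and Noetherian induction, the relevant locus has a finite stratification with the following property. Each stratum has a finite \'etale cover $T$, open in a smooth projective variety $\overline T$, and there is a weakly semi-stable family over $\overline T$ which is smooth and fiberwise birational to the universal family over $T$. We take $T$ disjoint from the toroidal boundary.

After a bounded base change, our point lifts to an arc in $\overline T$ with generic point in $T$. The pull-back $\mathcal W\to\DD$ is toroidal with reduced special fiber, so $(\mathcal W,W_0)$ is log canonical. Multiply a volume form by a power of $t$ so that its divisor is effective and omits some component of $W_0$. Then all weights are nonnegative, and this component has weight zero. Hence $\mu=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:boundary}]
By Lemma \ref{lemm:threshold}, it suffices to show that $\mu_P\leq c\,m_P$, and that $\mu_P\leq c$ if $F$ is simply connected. Restrict to a general disc transversal to $P$, and write $F$ for the resulting variety over $\KK$.

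Suppose first that $F$ is geometrically simply connected. Over $\overline\KK$ it is a product of hyperk\"ahler and Calabi--Yau manifolds, and the projections are unique up to permutation \cite{Bea83a,Bea83b}. After a base change of degree at most $d!$, the Galois group preserves each projection, so the decomposition is defined over $\KK$. By Theorem \ref{theo:main} and Lemma \ref{lemm:factors}(2), a further bounded base change gives $\mu=1$ for every factor. Lemma \ref{lemm:basic}(5) and (3) then bound $\mu(F)$.

In general, choose a divisor of multiplicity $m_P$ on a smooth model. A curve transversal to it at a general point gives a rational point $x$ of $F$ after the base change of degree $m_P$. It remains to bound $\mu(F)$ when such a point exists.

The minimal Beauville--Bogomolov cover of $F_{\overline\KK}$ is Galois and unique \cite{Bea83b}. So the corresponding subgroup of the \'etale fundamental group is preserved by the Galois action defined by $x$. The cover therefore descends to an \'etale cover $\widetilde F\to F$ over $\KK$ with a rational point. Its Albanese factor and its simply connected factors are again unique up to permutation. So after a bounded base change, $\widetilde F$ is the product over $\KK$ of an Abelian variety and of manifolds as in the first case. Using also Lemma \ref{lemm:factors}(1), we find that $\mu(\widetilde F)$ is bounded. Finally $\mu(F)\leq\mu(\widetilde F)$ by Lemma \ref{lemm:basic}(4). No bound for the degree of the cover is needed.
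\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:index}]
Apply Theorem \ref{theo:boundary} with $\Delta=0$ and $\epsilon=1$. A component of multiplicity $m$ in the fiber over $P$ satisfies $1/m\geq1-b_P\geq1/c$. So $m\leq c$.

Choose a rational top form on $X$ which is nowhere zero on the generic fiber. Its divisor is vertical and relatively numerically trivial, so it equals $f^*D$ for a $\QQ$-divisor $D$. Since $f^*D$ is integral, so is $c!\,D$. Thus $c!\,K_X$ is Cartier.

The canonical bundle formula gives $\deg D\geq2g(Y)-2$. If $\kappa(X)=1$, then also $\deg(c!\,D)\geq1$. Hence $\deg(2\,c!\,D)\geq2g(Y)$, and this divisor is free. Take $I=2\cdot c!$.
\end{proof}

\begin{rema}\label{rema:limits}
For a split type, the group of isometries used in Proposition \ref{prop:independent} can be finite, and our argument no longer compares all polarizations. We do not know whether Theorem \ref{theo:main} holds in that case. A Calabi--Yau manifold of dimension at least three has $h^{2,0}=0$, so it has no Noether--Lefschetz divisors along which to change the polarization. Removing the bound $\nu$ from Theorem \ref{theo:boundary} would therefore need a different idea. The effective $b$-semi-ampleness conjecture of Prokhorov and Shokurov for such fibers is also not addressed here.
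\end{rema}

\begin{thebibliography}{EFGMS25}

\bibitem[AK00]{AK00} D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. 139 (2000).

\bibitem[Amb04]{Amb04} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. 67 (2004).

\bibitem[BFMT25]{BFMT25} B. Bakker, S. Filipazzi, M. Mauri and J. Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem[Bea83a]{Bea83a} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem[Bea83b]{Bea83b} A. Beauville, \emph{Some remarks on K\"ahler manifolds with $c_1=0$}, in Classification of algebraic and analytic manifolds, Progr. Math. 39, 1983.

\bibitem[Bir12]{Bir12} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).

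\bibitem[Bir23]{Bir23} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, preprint, 2023.

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Bla48]{Bla48} H. Blaney, \emph{Indefinite quadratic forms in $n$ variables}, J. London Math. Soc. 23 (1948).

\bibitem[Bor72]{Bor72} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972).

\bibitem[BJ17]{BJ17} S. Boucksom and M. Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. 4 (2017).

\bibitem[EFGMS25]{EFGMS25} P. Engel, S. Filipazzi, F. Greer, M. Mauri and R. Svaldi, \emph{Boundedness of some fibered K-trivial varieties}, arXiv:2507.00973.

\bibitem[EM26]{EM26} P. Engel and M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

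\bibitem[FC90]{FC90} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FS86]{FS86} R. Friedman and F. Scattone, \emph{Type III degenerations of K3 surfaces}, Invent. Math. 83 (1986).

\bibitem[Fuj03]{Fuj03} O. Fujino, \emph{A canonical bundle formula for certain algebraic fiber spaces and its applications}, Nagoya Math. J. 172 (2003).

\bibitem[Fuj11]{Fuj11} O. Fujino, \emph{Semi-stable minimal model program for varieties with trivial canonical divisor}, Proc. Japan Acad. Ser. A 87 (2011).

\bibitem[Fuj22]{Fuj22} O. Fujino, \emph{Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.

\bibitem[HT13]{HT13} B. Hassett and Y. Tschinkel, \emph{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc. Math. J. 13 (2013).

\bibitem[HLS26]{HLS26} Z. Hu, K. Liu and Y. Shen, \emph{Uniform indices and effective Iitaka fibrations}, arXiv:2612.25064.

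\bibitem[Huy99]{Huy99} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999); erratum, 152 (2003).

\bibitem[Kim24]{Kim24} H. Kim, \emph{A remark on Fujino's work on the canonical bundle formula via period maps}, arXiv preprint, 2024.

\bibitem[Kol23]{Kol23} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem[KLSV18]{KLSV18} J. Koll\'ar, R. Laza, G. Sacc\`a and C. Voisin, \emph{Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier 68 (2018).

\bibitem[Mar11]{Mar11} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer Proc. Math. 8, 2011.

\bibitem[MZ13]{MZ13} D. Matsushita and D.-Q. Zhang, \emph{Zariski F-decomposition and Lagrangian fibration on hyperk\"ahler manifolds}, Math. Res. Lett. 20 (2013).

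\bibitem[MN15]{MN15} M. Musta\c{t}\u{a} and J. Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015).

\bibitem[Nak04]{Nak04} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[OAI26]{OAI26} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[Sch73]{Sch73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[SGA7]{SGA7} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, 1972.

\bibitem[Ver13]{Ver13} M. Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013); erratum, 169 (2020).

\end{thebibliography}

\end{document}
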